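\documentclass{amsart}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Omb}{\overline\Omega{}^1}
\newcommand{\wt}{\widetilde}
\newcommand{\Art}{\mathbf{Art}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
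\DeclareMathOperator{\fil}{fil}

\begin{document}

\title{A rational threefold with no liftable cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Achinger and Zdanowicz showed that the blow-up $X$ of $\PP^3$ in its $\FF_p$-rational points and lines does not lift. We prove that no smooth proper variety with a surjective morphism to $X$ lifts to characteristic zero, even formally, and that no normal one lifts to $W_2(k)$. It follows that every smooth projective variety of dimension at least three has a blow-up with the same property. We also obtain a simply connected threefold which is not even rationally dominated by a liftable smooth proper variety.
\end{abstract}

\maketitle

\section{Introduction}

A lifting to characteristic zero makes Hodge theory available for a variety in characteristic $p$, and a lifting to $W_2(k)$ already gives some of its consequences \cite{DI}. When a variety does not lift, one may look for a liftable variety which maps onto it. Such a cover often exists. Serre's non-liftable variety \cite{Ser61} is a quotient of a complete intersection, and the non-liftable blow-up of the graph of Frobenius in \cite[Theorem 2.1]{AZ} has a liftable purely inseparable cover.

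Van Dobben de Bruyn \cite{vDdB} found surfaces which are not rationally dominated by any smooth proper variety lifting, as a scheme, to characteristic zero. His proof uses the fundamental group to lift maps to curves of genus at least two. For simply connected varieties, the results we know of concern only the variety itself. Non-liftable rational varieties were constructed by Liedtke and Satriano \cite{LS} and by Achinger and Zdanowicz \cite{AZ}, and Hu and Zhang \cite{HZ} gave a simply connected example where the obstruction lies in the $\ell$-adic cohomology ring.

We say that a proper variety $X$ has \emph{no liftable cover} if the following holds for every proper variety $Y$ with a surjective morphism $Y\to X$:
\begin{enumerate}
\item[(a)] if $Y$ is normal, then it does not lift to $W_2(k)$;
\item[(b)] if $Y$ is smooth, then it does not lift to characteristic zero, even formally.
\end{enumerate}
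No condition is imposed on the dimension of $Y$, or on the degree or separability of the morphism. We give two examples, in every characteristic.

The first is the threefold of \cite[Theorem 3.1]{AZ}, the blow-up of $\PP^3$ in all $\FF_p$-rational points and lines. That theorem says that it lifts to no ring in which $p\neq0$, although it is rational and ordinary, with torsion-free crystalline cohomology and with $\ell$-adic cohomology generated by algebraic cycles. In Theorem~\ref{thm:main} we show that \emph{this threefold has no liftable cover}. Consequently every smooth projective variety of dimension at least three has a smooth blow-up with no liftable cover (Corollary~\ref{cor:blowup}). The bound on the dimension is optimal, because smooth rational surfaces lift. Normality cannot be omitted from (a) (Remark~\ref{rem:normal}).

A rational variety is of course rationally dominated by a liftable one. Our second example is a simply connected threefold for which, with $Y$ smooth, (a) and (b) hold even for dominant rational maps (Theorem~\ref{thm:second}).

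The proofs in \cite{LS,AZ} descend a lifting along a blow-up. A lifting of $Y$ does not descend along an arbitrary cover, so we have to work on $Y$. The key observation is that every boundary divisor of the threefold is a whole fibre of a generically finite map to a Grassmannian. It therefore behaves, on any cover, like a subset of codimension three. For (a), we show that every cover carries a negatively twisted one-form with poles only along such fibres, and we exclude this by a variant of the argument of Deligne, Illusie and Raynaud. For (b), we show that a multiple of such a fibre lifts along with $Y$ (Proposition~\ref{prop:divisor}). From the lifted divisors we build a representation of the matroid $\PP^2(\FF_p)$ in characteristic zero. The general statements used in both arguments are proved in \S\ref{sec:tech}.

\subsection{Notation}

The field $k$ is algebraically closed of characteristic $p>0$, and varieties are integral. We write $\Omb_Y$ for $\Omega^1_{Y/k}$ modulo torsion, and $C$ for the Cartier operator.

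The letter $R$ denotes a complete discrete valuation ring of characteristic zero with residue field $k$ and uniformizer $\pi$. We write $\Art_R$ for the category of Artinian local $R$-algebras with residue field $k$. A \emph{formal lifting} of $Y$ is a flat $\pi$-adic formal $R$-scheme $\cY$ with special fibre $Y$, and $Y_A$ is its base change to $A\in\Art_R$. We do not assume that $\cY$ is algebraizable. Since $k$ is arbitrary, our results also cover liftings with a larger residue field.

\section{The first example}

Let $V=\FF_p^4$ and let $\PP^3$ be the space of lines in $V\otimes k$. Let $X_1$ be the blow-up of $\PP^3$ in all $\FF_p$-rational points, and $X$ the blow-up of $X_1$ in the strict transforms of all $\FF_p$-rational lines.

\begin{thm}\label{thm:main}
Let $Y$ be a proper variety and $f\colon Y\to X$ a surjective morphism.
\begin{enumerate}
\item[(a)] If $Y$ is normal, then $Y$ does not lift to $W_2(k)$.
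\item[(b)] If $Y$ is smooth, then $Y$ has no formal lifting to characteristic zero. Moreover, there is an integer $e$ such that $p^eA=0$ for every $A\in\Art_{W(k)}$ to which $Y$ lifts.
\end{enumerate}
\end{thm}

The proof uses three propositions. The first describes the geometry of $X$, the second is used for (a), and the third for (b).

Each subspace $0\neq T\subsetneq V$ determines a prime divisor $E_T$ on $X$, namely the exceptional divisor over a rational point or line, or the strict transform of a rational plane. We use the letters $L$ and $\Pi$ for subspaces of dimension two and three, and call them lines and planes. The total transform of a plane is
\[
H_\Pi=\sum_{T\subseteq\Pi}E_T .
\]
The two blow-ups separate $E_T$ from $E_{T'}$ unless one of $T,T'$ contains the other. Hence, for a fixed line $L$, the $p+1$ divisors
\[
G_{L,\Pi}=\sum_{T\subseteq\Pi,\ T\not\subseteq L}E_T\qquad(\Pi\supset L)
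\]
are pairwise disjoint. They are fibres of the morphism $u_L\colon X\to\PP^1$ given by projection from $L$.

Let $F$ be the operation of raising the coordinates of a vector, in an $\FF_p$-rational basis, to the $p$-th power. The following maps come from the known description of $X$ as a compactified Deligne--Lusztig variety (see \cite{RTW,Lan}). We include a proof of what we need.

\begin{prop}\label{prop:geometry}
For $i=1,2,3$, the formula $x\mapsto x\wedge Fx\wedge\dots\wedge F^{i-1}x$ defines a morphism
\[
g_i\colon X\to\PP({\textstyle\bigwedge^i}V\otimes k)
\]
with three-dimensional image. If $\dim T=i$, then $E_T$ is the scheme-theoretic fibre of $g_i$ over the point $[\bigwedge^iT]$.
\end{prop}

\begin{proof}
Let $\Lambda\subset V^\vee$ have dimension $i$. Pairing the formula with a generator of $\bigwedge^i\Lambda$ gives a Moore determinant $M_\Lambda$. Up to a nonzero constant, it is the product of the linear forms in $\PP(\Lambda)(\FF_p)$. Its order along $E_T$ is therefore the number of $\FF_p$-points of $\PP(\Lambda\cap T^\perp)$.

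For a flag $T_1\subset T_2\subset T_3$, let $X^\circ$ be the complement of all $E_T$ other than $E_{T_1},E_{T_2},E_{T_3}$. These open sets cover $X$. Choose coordinates with $T_j^\perp=\langle x_j,\dots,x_3\rangle$, and put $\Lambda_0=\langle x_0,\dots,x_{i-1}\rangle$. We have
\[
\dim(\Lambda\cap T_j^\perp)\geq\max(i-j,0),
\]
with equality for all $j$ exactly when $\Lambda\cap T_i^\perp=0$. Thus $M_\Lambda/M_{\Lambda_0}$ is regular on $X^\circ$. It is a unit if $\Lambda\cap T_i^\perp=0$, and it vanishes on $E_{T_i}$ otherwise. In particular $g_i$ is a morphism.

The fibre over $[\bigwedge^iT]$ is cut out by the $M_\Lambda/M_{\Lambda_0}$ with $\Lambda\cap T^\perp\neq0$. If $T\neq T_i$, one of these is a unit. If $T=T_i$, they all vanish on $E_{T_i}$, and the one with $\Lambda=\langle x_0,\dots,x_{i-2},x_i\rangle$ has divisor exactly $E_{T_i}$ on $X^\circ$. This identifies the fibre.

Finally, if $x\in\PP^3(k)$ lies on no rational plane, then $x,Fx,F^2x,F^3x$ are linearly independent. For $P=\langle x,\dots,F^{i-1}x\rangle$ we then have $P\cap FP=F\langle x,\dots,F^{i-2}x\rangle$. By induction on $i$, the space $P$ determines $x$. So $g_i$ is generically injective.
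\end{proof}

The next proposition says that, after extracting all possible $p$-th roots, one of the three maps $g_i\circ f$ is tangent to the foliation $\sum z_j^p\,\partial/\partial z_j$. This is the foliation used by Hirokado \cite{Hir}.

\begin{prop}\label{prop:form}
Let $Y$ be normal and proper, and $f\colon Y\to X$ surjective. Then there is a morphism $\varphi\colon Y\to\PP^N$ with three-dimensional image such that
\[
H^0\bigl(U,\Omb_Y\otimes\varphi^*\cO(1-p)\bigr)\neq0,\qquad\text{where } U=Y\setminus\varphi^{-1}\bigl(\PP^N(\FF_p)\bigr).
\]
\end{prop}

\begin{proof}
Let $K=k(Y)$, and let $x\in V\otimes K$ represent the map $Y\to\PP^3$. Any four consecutive vectors $F^jx\in V\otimes\overline K$, $j\in\mathbb Z$, are linearly independent. Put
\[
V_i^a=F^{-a}\langle x,Fx,\dots,F^{i-1}x\rangle\subseteq V\otimes\overline K\qquad(0\le i\le4).
\]
For $i=1,2,3$, let $a_i\geq0$ be the largest $a$ for which $V_i^a$ is defined over $K$. It exists because $g_i\circ f$ is not constant and $\bigcap_aK^{p^a}=k$. For $i=1,2$ we have
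\[
V_{i+1}^a=V_i^a+FV_i^a,\qquad V_i^{a-1}=V_{i+1}^a\cap FV_{i+1}^a ,
\]
and hence $a_i\leq a_{i+1}\leq a_i+1$.

Put $a=a_1$, and let $i\le3$ be the largest index with $a_i=a$. Then $V_{i-1}^a$, $V_i^a$ and $V_{i+1}^{a+1}$ are all defined over $K$. Set
\[
P=V_i^a,\qquad P_-=FV_{i-1}^a,\qquad P_+=FV_{i+1}^{a+1}.
\]
The spaces $P_-$ and $P_+$ have bases with coordinates in $K^p$, and $P$, $FP$ are distinct subspaces lying between them. Let $z\in\bigwedge^iV\otimes K$ be a Pl\"ucker vector of $P$. Then $z$ and $Fz$ span the two-dimensional space $(\bigwedge^{i-1}P_-)\wedge P_+$. This space has a basis killed by $d$, so
\[
dz=z\otimes\beta+Fz\otimes\alpha
\]
for unique $\alpha,\beta\in\Omega^1_{K/k}$. If we scale $z$ so that one of its coordinates is $1$, then $\beta=-\alpha$ and
\begin{equation}\label{eq:alpha}
dz_j=(z_j^p-z_j)\,\alpha\qquad\text{for all }j.
\end{equation}
If $\alpha$ were zero, all $z_j$ would lie in $K^p$, contradicting the maximality of $a_i$.

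The vector $F^az$ defines the morphism $g_i\circ f$. Since $Y$ is normal, $z$ also defines a morphism $\varphi$, and its image has dimension three. Replacing $z$ by $cz$ multiplies $\alpha$ by $c^{1-p}$, so $\alpha$ is a rational section of $\Omb_Y\otimes\varphi^*\cO(1-p)$. Near a point of $U$, we can scale $z$ so that all $z_j$ are regular and one of them is $1$. Some $z_j^p-z_j$ is then a unit, and \eqref{eq:alpha} shows that $\alpha$ is regular there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
If $Y$ lifts to $W_2(k)$, the group in Proposition~\ref{prop:form} is zero by Proposition~\ref{prop:vanishing}.
\end{proof}

For (b), we lift powers of the rational linear forms. The use of a third fibre in the following proof is modelled on Totaro's theorem on three disjoint divisors \cite{Tot}.

\begin{prop}\label{prop:sections}
Let $Y$ be smooth and proper, $f\colon Y\to X$ surjective, and $\cY$ a formal lifting of $Y$ over $R$. After a finite extension of $R$, there exist $n\geq1$ and relative effective Cartier divisors $\cE_T\subset\cY$ lifting the divisors $nf^*E_T$, such that the divisors $\cH_\Pi=\sum_{T\subseteq\Pi}\cE_T$ are all linearly equivalent.
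\end{prop}

\begin{proof}
By Proposition~\ref{prop:geometry}, each $f^*E_T$ is a scheme-theoretic fibre of a morphism with three-dimensional image. Proposition~\ref{prop:divisor} gives the divisors $\cE_T$, for a common $n$. We may still multiply all of them by a positive integer, so it suffices to show that each $\cO(\cH_\Pi-\cH_{\Pi'})$ is torsion.

Any two distinct planes belong to a triple $\Pi_1,\Pi_2,\Pi_3$ with no common line. Taking indices modulo $3$, put
\[
L_i=\Pi_{i+1}\cap\Pi_{i+2},\qquad v_i=u_{L_i}\circ f,\qquad \lambda_i=\cO(\cH_{\Pi_{i+1}}-\cH_{\Pi_{i+2}}).
\]
The $\lambda_i$ are trivial on $Y$, and their product is trivial. Choose a third plane $\Pi_i'\supset L_i$. Let $\cG_i$ be the lifting of $nf^*G_{L_i,\Pi_i'}$ obtained by adding up the relevant $\cE_T$. It is disjoint from the support of $\cH_{\Pi_{i+1}}-\cH_{\Pi_{i+2}}$, so $\lambda_i$ is trivial on $\cG_i$. After extending $R$, there are finite surjections $\cZ_i\to\cG_i$ such that $\cZ_i$ is flat over $R$ with reduced special fibre $Z_i$ (\S\ref{sec:picard}).

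Let $\Psi$ be the kernel of the homomorphism of formal Picard functors
\[
\widehat{\Pic}{}_{\cY}^{\,3}\to\widehat{\Pic}_{\cY}\times\prod_i\widehat{\Pic}_{\cZ_i},\qquad
(\mu_i)\mapsto\bigl(\mu_1\mu_2\mu_3,\ (\mu_i|_{\cZ_i})\bigr).
\]
It is pro-representable, and $(\lambda_1,\lambda_2,\lambda_3)$ is an $R$-point of it. Its special fibre is the completion at the origin of the kernel $\Gamma$ of the corresponding homomorphism of Picard schemes over $k$. By Lemma~\ref{lem:finite}, it suffices to prove that $\dim\Gamma=0$.

Since $\Pic^0_Y$ is proper, $B=\Gamma^0_{\rm red}$ is an abelian variety. The three projections $B\to\Pic_Y$ correspond to line bundles on $Y\times B$. After normalizing these at a point of $Y$, we obtain morphisms
\[
b_i\colon Y\to B^\vee,\qquad b_1+b_2+b_3=0 .
\]
By the definition of $\Gamma$, the map $b_i$ is constant on each connected component of $Z_i$. It therefore sends one fibre of $v_i$ to a finite set. The image $C_i$ of $(v_i,b_i)\colon Y\to\PP^1\times B^\vee$ is thus an irreducible curve, finite over $\PP^1$.

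Let $Y_1$ be an irreducible component of $f^{-1}(E_{\Pi_1})$ dominating $E_{\Pi_1}$. On $Y_1$ the maps $v_2$ and $v_3$ are constant, while $v_1$ is not. Hence $b_2$ and $b_3$ are constant on $Y_1$, and so is $b_1$. But $Y_1$ surjects onto $C_1$, so $b_1$ is constant on $Y$. By symmetry all $b_i$ are constant. The three projections $B\to\Pic_Y$ are then zero, and $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that $\cY$ is a formal lifting. Proposition~\ref{prop:sections} gives a line bundle $\cL$ on $\cY$ with sections $s_\Pi$ whose divisors are $\cH_\Pi$. The ring of a nonempty affine open subset of $\cY$ disjoint from these divisors is a domain. Let $\cK$ be its fraction field, and $K_0$ that of $R$. We claim that three distinct planes $\Pi_0,\Pi_1,\Pi_2$ contain a common line if and only if the functions
\[
s_{\Pi_1}/s_{\Pi_0},\quad s_{\Pi_2}/s_{\Pi_0}\in\cK
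\]
are algebraically dependent over $K_0$.

Suppose there is no common line. The reductions of the two functions modulo $\pi$ are, up to constants, the $n$-th powers of the pull-backs of two affine coordinates on $\PP^3$. They are algebraically independent over $k$, so the functions themselves are algebraically independent over $K_0$.

Suppose the three planes contain $L$. Then the $s_{\Pi_j}$ are sections of $\cM=\cL(-\sum_{T\subseteq L}\cE_T)$, whose restriction to $Y$ is $(u_L\circ f)^*\cO(n)$. The rank of $H^0(\cY,\cM^d)$ is at most $h^0(Y,\cM^d|_Y)$, which grows linearly in $d$. The $\binom{d+2}2$ monomials of degree $d$ in the three sections are therefore linearly dependent for large $d$. This proves the claim.

We now pass to differentials, following Ingleton \cite{Ing}. In characteristic zero, elements of $\cK$ are algebraically independent over $K_0$ exactly when their differentials are linearly independent over $\cK$. Fix a plane $\Pi_0$ and consider the vectors
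\[
\bigl(1,\ d\log(s_\Pi/s_{\Pi_0})\bigr)\in\cK\oplus\Omega^1_{\cK/K_0}.
\]
By the claim, the vectors of three distinct planes are linearly dependent if and only if the planes contain a common line. The planes through a fixed rational point form a copy of $\PP^2(\FF_p)$. We have thus embedded $\PP^2(\FF_p)$ in a projective space over $\cK$, preserving collinearity and non-collinearity.

This is impossible, by a classical argument which is also used in \cite[\S3]{AZ}. The image spans a plane, and we may assume that the standard frame goes to the standard frame. The points $(m:0:1)$, $m\geq0$, are obtained from the frame by joining points and intersecting lines, by a construction valid over every field. So $(m:0:1)$ goes to $(m:0:1)$, and taking $m=p$ gives $p=0$ in $\cK$.

For the last assertion, let $S$ be the versal deformation ring of $Y$ over $W(k)$. Suppose that $p$ is not nilpotent in $S$, and choose a prime $\mathfrak p$ maximal among those not containing $p$. Then $S/\mathfrak p$ is a one-dimensional complete local domain of characteristic zero. Its normalization is a ring $R$ over which $Y$ lifts formally, a contradiction. Hence $p^eS=0$ for some $e$.
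\end{proof}

\begin{cor}\label{cor:blowup}
Every smooth projective variety $M$ of dimension at least three can be turned into a variety with no liftable cover by at most three blow-ups in smooth, possibly disconnected, centres.
\end{cor}

\begin{proof}
Choose four general sections of a very ample line bundle. By Bertini's theorem, every set of $r$ independent $\FF_p$-linear combinations of them cuts out a subscheme which is empty or smooth of codimension $r$. Blowing up their common zero locus therefore gives a surjection $M'\to\PP^3$ which is transversal to all rational points and lines. By transversality, $M'\times_{\PP^3}X$ is obtained from $M'$ by two blow-ups in smooth centres. It surjects onto $X$, so Theorem~\ref{thm:main} applies to all its covers.
\end{proof}

\begin{remark}\label{rem:normal}
Part (a) fails without normality, even with $W_n(k)$ in place of $W_2(k)$. Lift $X_1$ to $W_n(k)$ and put $q=p^{n-1}$. The strict transform of each rational line is the transversal intersection of the strict transforms of two rational planes. Let $s,t$ be local equations of the latter, defined over $\FF_p$, and let $\tilde s,\tilde t$ be lifts. The ideal $(\tilde s^q,\tilde t^q)$ does not depend on the choice of equations or lifts. Blowing up these ideals gives a flat lifting of the blow-up $Y$ of $X_1$ in the ideals $(s^q,t^q)$. The threefold $Y$ is an integral local complete intersection, and the $q$-th power Frobenius of $X_1$ induces a surjection $Y\to X$.
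\end{remark}

\begin{remark}
We do not know whether (b) holds for all normal $Y$. Our proof also gives no bound on the exponent $e$ independent of $Y$. For $Y=X$ one has $e=1$ by \cite{AZ}.
\end{remark}

\section{The second example}

By a theorem of Xie \cite{Xie}, valid over every infinite field, the intersection $Z_0$ of three general hypersurfaces of large degree in $\PP^6$ has ample cotangent bundle. In particular it contains no rational curve. Embed $X\times Z_0$ in a projective space, and let $Z$ be its intersection with three general cubic hypersurfaces.

\begin{thm}\label{thm:second}
The variety $Z$ is a simply connected smooth projective threefold. A smooth proper variety $Y$ with a dominant rational map to $Z$ has no lifting to $W_2(k)$ and no formal lifting to characteristic zero.
\end{thm}

\begin{proof}
The rational variety $X$ and the complete intersection $Z_0$ are simply connected, and hence so is their product. The first assertion follows from Bertini's theorem and the Lefschetz theorem for the \'etale fundamental group \cite[Exp.~XII]{SGA2}.

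Containing a given curve imposes at least four linear conditions on a cubic, while the fibres of the projections to $X$ and $Z_0$ move in three-dimensional families. So each successive general cubic lowers the maximal fibre dimension of both projections by one. Thus $Z\to X$ and $Z\to Z_0$ are finite, and therefore surjective.

It follows that $Z$ contains no rational curve. Every rational map from a smooth variety to $Z$ is then a morphism \cite[VI.1.9]{Kol}. Hence $Y$ surjects onto $X$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Technical background}\label{sec:tech}

This section is independent of the previous two. We prove finiteness statements for local cohomology (\S\ref{sec:local}) and deduce the vanishing theorem used for (a) (\S\ref{sec:W2}). We then lift contracted divisors (\S\ref{sec:witt} and \S\ref{sec:divisors}), and recall two facts about formal schemes (\S\ref{sec:picard}).

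\subsection{Cohomology with supports in a fibre}\label{sec:local}

In this subsection and the next, $Y$ is a normal proper variety and $\varphi\colon Y\to\PP^N$ is a morphism whose image $Z$ has dimension at least three. We fix a finite set $S$ of closed points of $Z$, and put
\[
D=\varphi^{-1}(S),\qquad U=Y\setminus D,\qquad\cO_Y(1)=\varphi^*\cO(1).
\]

\begin{lemma}\label{lem:local}
Let $\cF$ be a torsion-free coherent sheaf on $Y$.
\begin{enumerate}
\item The spaces $H^1_D(Y,\cF)$ and $H^2_D(Y,\cO_Y)$ are finite-dimensional, and $H^1_D(Y,\cO_Y)=0$.
\item For $m\gg0$ we have $H^0(U,\cF(-m))=0$ and $H^1(U,\cO_Y(-m))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the coherent sheaves $\omega^j(\cF)=\mathcal Ext^{-j}(R\varphi_*\cF,\omega_Z^\bullet)$ on $Z$. Let $y\in Z$ be a point whose closure has dimension $e$, and put $Y_y=Y\times_Z\Spec\cO_{Z,y}$. By local duality, the Matlis dual of $\omega^j(\cF)_y$ is
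\[
H^{j-e}_{\varphi^{-1}(y)}(Y_y,\cF).
\]
This group vanishes if $j<e$. It also vanishes if $j=e$ and $y$ is not the generic point, because $\cF$ is torsion-free. As $\dim Z\geq3$, we conclude that $\omega^0(\cF)=0$, that $\omega^1(\cF)$ has finite support, and that the support of $\omega^2(\cF)$ has dimension at most one.

In particular, for $e\le1$ the module $H=H^1_{\varphi^{-1}(y)}(Y_y,\cO)$ has finite length, so it is killed by some nonzero $t\in\cO_{Z,y}$. Now $H=\Gamma(Y_y,\iota_*\cO/\cO)$, where $\iota$ is the inclusion of the complement of the fibre. By normality, a nonzero element of $H$ has a pole along some prime divisor. Its $p^r$-th powers are elements of $H$ with poles of unbounded order, and $t$ cannot kill them all. Hence $H=0$. Taking $e=0$ gives $\omega^1(\cO_Y)=0$, and taking $e=1$ shows that $\omega^2(\cO_Y)$ has finite support. This proves (1).

For (2), let $i=0$, or let $i=1$ and $\cF=\cO_Y$. In both cases $\omega^i(\cF)=0$ and $\omega^{i+1}(\cF)$ has finite support. Consider the exact sequence
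\[
H^i(Y,\cF(-m))\to H^i(U,\cF(-m))\to H^{i+1}_D(Y,\cF(-m))\to H^{i+1}(Y,\cF(-m)).
\]
For $m\gg0$, duality and Serre vanishing on $Z$ show that $H^j(Y,\cF(-m))$ is dual to $H^0(Z,\omega^j(\cF)(m))$. So the first term is zero. The last arrow is dual to the map from $H^0(Z,\omega^{i+1}(\cF)(m))$ to the sum of the stalks at the points of $S$. That map is surjective, so the last arrow is injective.
\end{proof}

\subsection{Vanishing modulo $p^2$}\label{sec:W2}

We adapt the proof of Kodaira vanishing in \cite[\S2]{DI} to the open and possibly singular variety $U$.

\begin{prop}\label{prop:vanishing}
If $U$ lifts to $W_2(k)$, then $H^0(U,\Omb_Y(-m))=0$ and $H^1(U,\cO_Y(-m))=0$ for all $m\geq1$.
\end{prop}

\begin{proof}
Let $M$ be a line bundle on $U$ with $H^0(U,\Omb_Y\otimes M^p)=0$ and $H^1(U,M^p)=0$. By Lemma~\ref{lem:local}(2), it suffices to prove the same two vanishings with $M$ in place of $M^p$. Fix an affine open cover $(U_a)$, and let $d$ denote the canonical connection on $M^p$.

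Let $(\xi_{ab})$ be a cocycle with values in $M$, and write $\xi_{ab}^p=c_a-c_b$. The $dc_a$ glue to a section of $\Omb_Y\otimes M^p$, so they vanish. By normality each $c_a$ is a $p$-th power. Hence $\xi$ is a coboundary, and $H^1(U,M)=0$.

Now let $\alpha\in H^0(U,\Omb_Y\otimes M)$, and let $\wt U$ be the lifting. Over the smooth locus of $U$, the Frobenius lifts locally to $\wt U$. For such a local lift $\wt F$, write $\wt F(\tilde h)=\tilde h^p+p\,\delta_{\wt F}(\tilde h)$. Recall from \cite[\S2]{DI} that the formulas
\[
\zeta_{\wt F}(g\,dh)=g^p\bigl(h^{p-1}dh+d\delta_{\wt F}(\tilde h)\bigr),\qquad
\eta_{\wt F,\wt F'}(g\,dh)=g^p\bigl(\delta_{\wt F}(\tilde h)-\delta_{\wt F'}(\tilde h)\bigr)
\]
give well-defined $p$-linear maps on $\Omega^1$, independent of the lift $\tilde h$ of $h$.

On $U_a$ write $\alpha=\sum_sg_s\,dh_s$, where the $g_s$ are sections of $M$ and the $h_s$ are regular functions. Choose lifts $\tilde h_s$ to $\wt U_a$, and put
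\[
\beta_a=\sum_sg_s^ph_s^{p-1}dh_s,\qquad\gamma_a(\wt F)=\sum_sg_s^p\,\delta_{\wt F}(\tilde h_s).
\]
The form $\beta_a$ is a section of $\Omb_Y\otimes M^p$ on all of $U_a$. The difference $\gamma_a(\wt F)-\gamma_a(\wt F')=\eta_{\wt F,\wt F'}(\alpha)$ does not depend on $a$. So $\gamma_{ab}=\gamma_a(\wt F)-\gamma_b(\wt F)$ does not depend on $\wt F$, and defines a section of $M^p$ on the smooth locus of $U_a\cap U_b$. By normality it extends to $U_a\cap U_b$. These sections form a cocycle, so we can write $\gamma_{ab}=c_a-c_b$.

Since $\beta_a+d\gamma_a(\wt F)=\zeta_{\wt F}(\alpha)$, we have $\beta_a-\beta_b=-d\gamma_{ab}$. The forms $\beta_a+dc_a$ therefore glue to a section of $\Omb_Y\otimes M^p$, which must be zero. On the smooth locus, $\alpha=C(\beta_a+dc_a)=0$.
\end{proof}

\subsection{Witt vectors with poles}\label{sec:witt}

Let $D$ be an effective Cartier divisor on a smooth variety, and $j$ the inclusion of its complement. For an abelian sheaf $\cA$ which injects into $j_*j^*\cA$, put
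\[
\cA(*)=j_*j^*\cA,\qquad Q(\cA)=\cA(*)/\cA .
\]
As $j$ is affine, $H^i(Q(\cF))=H^{i+1}_D(\cF)$ for every vector bundle $\cF$ and $i\ge0$.

Suppose first that $D$ has simple normal crossing support. For rational $m\geq0$, write $\cO(mD)=\cO(\lfloor mD\rfloor)$ and $\Omega_m=\Omega^1(\log D_{\rm red})\otimes\cO(mD)$. We use the filtration of Brylinski and Kato \cite{Bry,Kat},
\[
\fil_mW_n=\bigl\{(a_0,\dots,a_{n-1})\in W_n\cO(*)\ :\ a_i^{p^{n-1-i}}\in\cO(mD)\text{ for all }i\bigr\}.
\]
These are $W_n\cO$-submodules with union $W_n\cO(*)$. They satisfy $\fil_0W_n=W_n\cO$ and $F^{-1}(\fil_{pm}W_n)=\fil_mW_n$, where $F$ is the Witt vector Frobenius. We also use Serre's additive map \cite{Ser58}
\[
\partial_n\colon W_n\cO(*)\to\Omega^1(*),\qquad(a_i)\mapsto\sum_ia_i^{p^{n-1-i}-1}da_i .
\]
It takes values in closed forms, kills the image of $F$, and maps $\fil_mW_n$ to $\Omega_m$. If $a'\in W_{n-1}\cO(*)$ is the truncation of $a$, then $C\partial_na=\partial_{n-1}a'$.

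\begin{lemma}\label{lem:strict}
We have an equality of sheaves $\partial_n^{-1}(\Omega_m)=F(W_n\cO(*))+\fil_mW_n$.
\end{lemma}

\begin{proof}
Only the inclusion $\subseteq$ needs proof. Work at a closed point, with parameters $t_1,\dots,t_d$ such that $D_{\rm red}=\{t_1\cdots t_r=0\}$. Every $b\in\cO(*)$ is uniquely a sum of elements $b_\nu\in\cO(*)^pt^\nu$, where $\nu\in\{0,\dots,p-1\}^d$. A submodule generated by a monomial contains $b$ if and only if it contains all $b_\nu$.

Write forms as $\omega=\sum\omega_i\,dt_i/t_i$. Then $\omega\in\Omega_m$ means that $\omega_i\in\cO(mD)$ for $i\le r$ and $\omega_i\in t_i\cO(mD)$ for $i>r$. We have $(db)_i=\sum_\nu\nu_ib_\nu$. So if $db\in\Omega_m$, then $b_\nu\in\cO(mD)$ for all $\nu\neq0$. This is the case $n=1$.

For closed $\omega$ we have $(C\omega)_i=((\omega_i)_0)^{1/p}$, so $C$ maps the closed forms in $\Omega_m$ to $\Omega_{m/p}$. Thus $\partial_na\in\Omega_m$ implies $\partial_{n-1}a'\in\Omega_{m/p}$. By induction, $a'$ lies in $F(W_{n-1}\cO(*))+\fil_{m/p}W_{n-1}$. After subtracting an element of $F(W_n\cO(*))+\fil_mW_n$, we may therefore assume that $a=(0,\dots,0,b)$. Then $\partial_na=db$, and the case $n=1$ applies.
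\end{proof}

We now drop the normal crossing assumption. Until the end of \S\ref{sec:divisors}, we assume the following:
\begin{itemize}
\item[$(\dagger)$] $Y$ is a smooth proper variety, $\varphi\colon Y\to\PP^N$ is a morphism whose image has dimension at least three, and the scheme-theoretic fibre $D$ over a closed point $z$ is a Cartier divisor.
\end{itemize}

\begin{lemma}\label{lem:poles}
For every vector bundle $\cF$ on $Y$ there is an integer $c\geq0$ such that, for all integers $m\geq0$, every global section of $\cF(*)/\cF(mD)$ is a section of $\cF((m+c)D)/\cF(mD)$. For $\cF=\cO_Y$ one can take $c=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}(1), some power $\fm_z^c$ kills $H^0(Q(\cF))$, and we can take $c=0$ if $\cF=\cO_Y$. Multiplying a section of $\cF(*)/\cF(mD)$ by an element of $\fm_z^m$ gives a section of $Q(\cF)$. So its local representatives become regular after multiplication by $\fm_z^{m+c}$. This ideal generates $\cO(-(m+c)D)$ along $D$.
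\end{proof}

The next statement is related to the vanishing theorems for Witt sheaves of Tanaka \cite{Tan} and Baudin \cite{Bau}. We need it integrally, not just up to $p$-torsion, and for maps which need not be birational.

\begin{prop}\label{prop:witt}
We have $\varprojlim_nH^1(Y,Q(W_n\cO_Y))=0$.
\end{prop}

\begin{proof}
Put $M_n=H^1(Y,Q(W_n\cO_Y))$. The Verschiebung gives exact sequences
\begin{equation}\label{eq:V}
M_{n-1}\xrightarrow{\ V\ }M_n\to M_1 .
\end{equation}
By Lemma~\ref{lem:local}(1), each $M_n$ is therefore a $W(k)$-module of finite length. We will find $n_0$ such that $M_n\to M_1$ is zero for $n\geq n_0$. Repeated use of \eqref{eq:V} then shows that $M_{n_0+r-1}=V^rM_{n_0-1}$ maps to zero in $M_r$ for every $r$, which proves the proposition.

\emph{Step 1. Passing to normal crossings.} The locus where $D_{\rm red}$ fails to have simple normal crossings has codimension at least two in $Y$. At its finitely many points of codimension two, apply embedded resolution of curves in a regular surface, and spread out. We obtain a closed subset $B\subset D$ of codimension at least three in $Y$, and a composition
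\[
\rho\colon Y'\to Y\setminus B
\]
of blow-ups in smooth centres over $D$, such that $D'=\rho^*D$ has simple normal crossing support.

We have $R\rho_*\cO_{Y'}=\cO_{Y\setminus B}$, and $H^i_B(Y,\cF)=0$ for $i\leq2$ and every vector bundle $\cF$. Hence the map
\begin{equation}\label{eq:pullback}
H^i(Y,Q(\cF))\to H^i(Y',Q(\rho^*\cF))
\end{equation}
is bijective for $i=0$ and injective for $i=1$. In particular, the conclusion of Lemma~\ref{lem:poles} holds for $\rho^*\Omega^1_Y$ on $Y'$. From now on, $\Omega_m$ and $\fil_m$ refer to $(Y',D')$. For some $c'$ we have $\rho^*\Omega_Y^1\subseteq\Omega_0\subseteq\rho^*\Omega_Y^1(c'D')$. It follows that there is an integer $c\ge0$ such that
\begin{equation}\label{eq:bound}
H^0(Y',\Omega^1(*)/\Omega_m)\to H^0(Y',\Omega^1(*)/\Omega_{m+c})\quad\text{is zero for all integers }m\geq0 .
\end{equation}

\emph{Step 2. Frobenius increases the order of poles.} Fix $n$. For integers $m\geq0$, put
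\[
P_m=H^1(Y',W_n\cO(*)/\fil_mW_n).
\]
Cohomology commutes with filtered colimits, so every $x\in P_0$ maps to zero in some $P_m$. Let $\mu(x)$ be the least such $m$. We claim that
\begin{equation}\label{eq:mu}
\mu(x)\leq\lceil\mu(Fx)/p\rceil+c .
\end{equation}
Define sheaves $\cC_m$ by the exact sequences
\[
0\to W_n\cO(*)/\fil_mW_n\xrightarrow{\ F\ }W_n\cO(*)/\fil_{pm}W_n\to\cC_m\to0 .
\]
By Lemma~\ref{lem:strict}, $\partial_n$ embeds $\cC_m$ in $\Omega^1(*)/\Omega_{pm}$. By \eqref{eq:bound}, the map $H^0(\cC_m)\to H^0(\cC_{m+c})$ is therefore zero. Now take $m=\lceil\mu(Fx)/p\rceil$. The image of $x$ in $P_m$ is killed by $F\colon P_m\to P_{pm}$, so it is the boundary of a section of $\cC_m$. It thus maps to zero in $P_{m+c}$, which proves \eqref{eq:mu}.

\emph{Step 3. A bound independent of $n$.} The image of $M_n$ in $P_0$ is a finitely generated $W(k)$-module, so $\mu$ attains a maximum $\mu_0$ on it. This image is stable under $F$, so \eqref{eq:mu} gives $\mu_0\leq\mu_0/p+1+c$. Hence $\mu_0\leq m_0:=2c+2$, and $M_n\to P_{m_0}$ is zero.

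The number $m_0$ does not depend on $n$. For large $n$ we have $\lfloor m_0p^{1-n}D'\rfloor=0$, so the first component of every section of $\fil_{m_0}W_n$ is regular. The truncation map $P_0\to H^1(Y',Q(\cO_{Y'}))$ then factors through $P_{m_0}$, and kills the image of $M_n$. By the injectivity of \eqref{eq:pullback}, the map $M_n\to M_1$ is zero.
\end{proof}

\subsection{Lifting contracted divisors}\label{sec:divisors}

For a functor $\Phi$ on $\Art_R$, we write $\Phi(R)=\varprojlim\Phi(R/\pi^m)$.

\begin{lemma}\label{lem:finite}
Suppose that $\Phi$ is pro-represented by a complete Noetherian local $R$-algebra $S$ with $\dim S/\pi S=0$. Then $\Phi(R)$ is finite.
\end{lemma}

\begin{proof}
By completeness, $S$ is a finite $R$-module. It therefore has only finitely many $R$-algebra homomorphisms to $R$.
\end{proof}

We apply this to a version with supports of the formal Brauer group of Artin and Mazur \cite{AM}.

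\begin{prop}\label{prop:divisor}
Assume $(\dagger)$, and let $\cY$ be a formal lifting of $Y$ over $R$. Then some positive multiple of $D$ lifts to a relative effective Cartier divisor on $\cY$.
\end{prop}

\begin{proof}
For $A\in\Art_R$, put
\[
Q_A=Q(1+\fm_A\cO_{Y_A}),\qquad\Phi(A)=H^1(Y,Q_A).
\]
Since $j$ is affine, a small extension $A'\to A$ with kernel $I$ gives an exact sequence
\[
0\to Q(\cO_Y)\otimes_kI\to Q_{A'}\to Q_A\to0 .
\]
By Lemma~\ref{lem:local}(1) and induction, $H^0(Y,Q_A)=0$ for all $A$. For any further map $A''\to A$, flatness gives an exact sequence
\[
0\to Q_{A'\times_AA''}\to Q_{A'}\oplus Q_{A''}\to Q_A\to0 .
\]
Hence $\Phi(A'\times_AA'')=\Phi(A')\times_{\Phi(A)}\Phi(A'')$. The tangent space of $\Phi$ is $H^2_D(Y,\cO_Y)$, which is finite-dimensional. By Schlessinger's criterion \cite[Theorem 2.11]{Sch}, $\Phi$ is pro-represented by a complete Noetherian local $R$-algebra $S$.

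The Artin--Hasse exponential identifies the group $1+s\cO_Y[s]/(s^{m+1})$ with $\prod_lW_{n(l,m)}\cO_Y$. Here $l$ runs over the positive integers prime to $p$, and $n(l,m)=\#\{i\geq0:lp^i\leq m\}$. The identification is compatible with truncation. So Proposition~\ref{prop:witt} gives
\[
\varprojlim_m\Phi\bigl(k[s]/(s^{m+1})\bigr)=0 .
\]
In other words, every local $k$-algebra homomorphism $S/\pi S\to k[[s]]$ factors through $k$. This forces $\dim S/\pi S=0$, since the normalization of a one-dimensional integral quotient would be isomorphic to $k[[s]]$. By Lemma~\ref{lem:finite}, the group $\Phi(R)$ is finite. Let $n$ be its order.

The divisor $D$ is a global section of $Q(\cO_Y^\times)$. The boundary maps of the exact sequences
\[
0\to Q_A\to Q(\cO_{Y_A}^\times)\to Q(\cO_Y^\times)\to0\qquad(A=R/\pi^m)
\]
send it to an element of $\Phi(R)$. Therefore $nD$ lifts to a section of $Q(\cO_{Y_A}^\times)$ for each such $A$. These sections are unique because $H^0(Y,Q_A)=0$, so they are compatible.

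It remains to check that they are effective. Each of them defines a line bundle $\cL_A\subset\cO_{Y_A}(*)$ lifting $\cO_Y(nD)$. The quotient $\cO_{Y_A}(*)/\cL_A=Q(\cL_A)$ is an iterated extension of copies of $\cO_Y(*)/\cO_Y(nD)$. By Lemma~\ref{lem:poles}, it has no nonzero global section. So $1$ is a section of $\cL_A$, and its zero scheme is a relative effective Cartier divisor lifting $nD$.
\end{proof}

\subsection{Reduced fibres and Picard functors}\label{sec:picard}

Two standard results were used in Proposition~\ref{prop:sections}.

The first is the reduced fibre theorem \cite{BLR}. Let $\cG$ be a flat formal $R$-scheme, topologically of finite type. After a finite extension of $R$, there is a finite surjection $\cZ\to\cG$ such that $\cZ$ is flat over $R$ and has reduced special fibre. One takes for $\cZ$ the normalization of $\cG$ in its reduced generic fibre, which is geometrically reduced because $R$ has characteristic zero.

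The second concerns a proper flat formal $R$-scheme $\cZ$ with reduced special fibre $Z$. Each connected component of $Z_A$ has ring of global functions $A$. Hence the functor
\[
\widehat{\Pic}_{\cZ}(A)=\ker\bigl(\Pic(Z_A)\to\Pic(Z)\bigr)
\]
is pro-represented by a complete Noetherian local $R$-algebra \cite[\S3]{Sch}, and $\widehat{\Pic}_{\cZ}(R)$ is the group of line bundles on $\cZ$ which are trivial on $Z$. The restriction of this functor to $k$-algebras is the completion of the Picard scheme $\Pic_Z$ at the origin. For the existence of $\Pic_Z$, and for the properness of $\Pic_Z^0$ when $Z$ is smooth, see \cite{Kle}.

\end{document}
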